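\documentclass[reqno,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newcommand\E{{\mathbb E}}
\renewcommand\Pr{{\mathbb P}}
\newcommand\Var{\operatorname{Var}}
\newcommand\cost{\operatorname{cost}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\eps{\varepsilon}
\newcommand\cA{{\mathcal A}}
\newcommand\cE{{\mathcal E}}
\newcommand\cK{{\mathcal K}}
\newcommand\cM{{\mathcal M}}

\begin{document}
\title{Upper tails for subgraph counts at all deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ count the copies in $G_{n,p}$ of a fixed graph $H$ that is not a matching. We determine $-\log\Pr(X\ge\E X+t)$, including the leading constant, for all deviations $t$ much larger than the standard deviation, whenever $p\to0$ exceeds the appearance threshold of $H$ by a factor $(\log n)^{\omega(1)}$. The answer is a deterministic variational problem: the naive mean-field problem, corrected by a Gaussian term and one entropy term. For cliques and $t=o(\E X)$ we solve this problem explicitly.
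\end{abstract}

\section{Introduction}
Let $X$ be the number of copies of a fixed graph $H$ in the binomial random graph $G_{n,p}$, with mean $\mu$ and variance $\sigma^2$. The central limit theorem for $X$ and the order of its lower tail exponent have long been known for every $H$; see~\cite{JLR}. The upper tail $\Pr(X\ge\mu+t)$ is harder, because a few well-placed edges can create many copies. Most work on it concerns $t=\Theta(\mu)$. There Janson, Oleszkiewicz and Ruci\'nski~\cite{JOR} found the exponent up to a logarithmic factor, which was later removed for cliques~\cite{Ch,DK}. Nonlinear large deviation theory~\cite{CV,CD,BGLZ,CoD} identified the leading constant for large $p$ by a mean-field variational problem. Sparser ranges were settled for connected regular graphs~\cite{HMS,BB} and stars~\cite{AS}. Very recently Cohen Antonir, Harel, Mousset and Samotij~\cite{CHMS} treated connected irregular graphs somewhat beyond the mean-field range, and a class of `stable' graphs in a nearly optimal range.

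Much less is known for $\sigma\ll t\ll\mu$, where Gaussian and clustered behaviour compete. The dependence of the exponent on $t$ is the subject of Problem~6.1 of Janson and Ruci\'nski~\cite{JR}. \v{S}ileikis and Warnke~\cite{SW} found its order of magnitude for stars in a wide range, and called for such estimates for other graphs. Gaussian asymptotics are known in restricted ranges~\cite{DE,FMN,GGS}. For triangles and $p$ above $\sqrt{(\log n)/n}$, Alvarado, de Oliveira and Griffiths~\cite{AOG} obtained the order of the exponent for essentially all $t$, and its constant in the non-localized regime. For arithmetic progressions in random sets, sharp results for almost all deviations are due to Harel, Mousset and Samotij~\cite{HMS2}.

In this paper we give one formula, sharp to first order, for arbitrary $H$ and arbitrary $t\gg\sigma$. It includes the transitions between Gaussian and clustered behaviour.

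\subsection{Main results}
Throughout, $H$ has $v$ vertices and $k$ edges, has no isolated vertices, and is not a matching. It need not be connected. We write $L:=\log n$ and assume that
\begin{equation}\label{eq:ass}
p\to0\qquad\text{and}\qquad\Lambda:=\min_{J\subseteq H,\ e_J\ge1}n^{v_J}p^{e_J}=L^{\omega(1)}.
\end{equation}
The second condition says that $p$ exceeds the appearance threshold of $H$ by more than any fixed power of $\log n$.

A \emph{plan} $(R,\xi)$ consists of a set $R\subseteq[n]$ of \emph{hubs} and a probability $\xi_e\in[0,1]$ for each pair $e$, such that $\xi_e\in\{0,1\}$ whenever $e$ meets $R$. Its \emph{support} is $\{e:\xi_e\ne p\}$. We write $\Pr_\xi,\E_\xi$ for the random graph with independent edge probabilities $\xi_e$. For $S\subseteq R$, let $n_S$ be the number of vertices outside $R$ whose neighbourhood in $R$ is $S$. Put $I_p(y):=y\log\frac yp+(1-y)\log\frac{1-y}{1-p}$ and $I_p(\xi):=\sum_eI_p(\xi_e)$, and define
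\begin{gather}
\cost(R,\xi):=I_p(\xi)-\log\frac{(n-|R|)!}{\prod_{S\subseteq R}n_S!},\label{eq:cost}\\
\Phi(t):=\min\biggl\{\cost(R,\xi)+\frac{(\mu+t-\E_\xi X)_+^2}{2\sigma^2}\biggr\},\label{eq:Phi}
\end{gather}
where the minimum is over all plans whose support has at most $n^2t/\mu$ pairs. Our first result says that $\Phi$ is the upper tail exponent.

\begin{theorem}[Upper tail problem for all graphs and deviations]\label{thm:main}
Fix $H$ and $\eps\in(0,1)$. Assume \eqref{eq:ass}, $t/\sigma\to\infty$ and $\mu+(1+\eps)t\le X(K_n)$.
\begin{enumerate}
\item[(i)] If $t\le\sigma L^{O(1)}$, then $-\log\Pr(X\ge\mu+t)=(1+o(1))\,t^2/(2\sigma^2)$.
\item[(ii)] If $t\ge\sigma L^2$, then for all large $n$
\[
(1-\eps)\,\Phi\bigl((1-\eps)t\bigr)\le-\log\Pr(X\ge\mu+t)\le(1+\eps)\,\Phi\bigl((1+\eps)t\bigr).
\]
\end{enumerate}
\end{theorem}
\noindent
Each term of the formula has a simple meaning. The quantity $I_p(\xi)$ is the usual mean-field price of making $G_{n,p}$ resemble $\xi$. The multinomial coefficient counts relabellings of $\xi$ which the hubs can tell apart, and which therefore give disjoint events. For instance, giving two vertices $d\gg np^2$ common neighbours costs about $d\log(d/np^2)$, whereas prescribing these neighbours costs $2d\log(1/p)$. Whatever the plan leaves of the deviation is supplied by a Gaussian fluctuation of the rest of the graph. The bound on the support prevents this fluctuation from being used twice.

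Our second result evaluates the exponent for cliques $K_r$. Put $g(y):=y\log(1+y/p)$, write $\{x\}$ for the fractional part of $x$, and let
\[
\kappa(a):=\tfrac12(r!\,a)^{2/r}\log\tfrac1p,\qquad
\chi(b):=n\lfloor x\rfloor g(1)+n\,g\bigl(\{x\}^{1/(r-1)}\bigr)\quad\text{with}\quad x:=\frac{(r-1)!\,b}{n^{r-1}p^{\binom{r-1}2}}.
\]

\begin{theorem}[Moderate deviations of clique counts]\label{thm:clique}
Let $H=K_r$ with $r\ge3$. If \eqref{eq:ass} holds and $\sigma L^2\le t=o(\mu)$, then $-\log\Pr(X\ge\mu+t)=(1+o(1))\Psi(t)$, where
\[
\Psi(t):=\min\Bigl\{\frac{s^2}{2\sigma^2}+\kappa(a)+\chi(b):\ s,a,b\ge0,\ s+a+b=t\Bigr\}.
\]
\end{theorem}
\noindent
Here $a$ copies come from one large clique, and $b$ copies from $\lfloor x\rfloor$ vertices of full degree together with one partial star. The mechanisms do mix. For example, where the clique first improves on the Gaussian mechanism alone, its share of the deviation jumps from $0$ to $(r-2)/(r-1)$. As far as we know, Theorem~\ref{thm:clique} is new even for triangles.

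\subsection{Some comments}
The work lies in the upper bound. We split the edges into \emph{heavy} ones, which lie in many copies of $H$, and \emph{light} ones. Light copies are controlled by a truncated count of Warnke~\cite{W}, also used in~\cite{SW}, for which we obtain the exact Gaussian constant. The heavy edges must be nearly extremal. We exploit this with a stability form of the entropy method for counting subgraphs~\cite{FK}: outside the hubs and some dense spots, heavy edges meet a typical copy in a \emph{matching}. This allows us to replace them by independent edges, and explains why a single entropy correction suffices for every $H$.

Dense spots are relatives of the cores in~\cite{HMS}, and covering by convex sets goes back to~\cite{CV,CoD}. An entropy correction to the mean-field problem appears in~\cite{CHMS}, which together with~\cite{AOG,HMS2} is the work closest to ours.

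Three limitations should be noted. For general $H$ we do not solve \eqref{eq:Phi} in closed form, and we keep the factors $1\pm\eps$ inside $\Phi$, as in the general theorem of~\cite{HMS}. We do not treat constant $p$, for which see~\cite{CV,GGS}. Finally, \eqref{eq:ass} excludes a polylogarithmic window above the threshold, where further mechanisms occur~\cite{SW2}.

\subsection{Organization}
Section~\ref{sec:upper} contains the upper bounds on the tail probability in Theorems~\ref{thm:main} and~\ref{thm:clique}. The matching lower bounds are in Appendix~\ref{sec:lower}.

\section{Upper bounds on the upper tail}\label{sec:upper}
After some preliminaries, Section~\ref{sec:core} gives the main argument, for $p\le n^{-c}$. Section~\ref{sec:dense} handles larger $p$, and Section~\ref{sec:clique} treats cliques.

We write $G=G_{n,p}$ and identify graphs with their edge sets. The \emph{load} $X_e$ of an edge, or $X_x$ of a vertex, is the number of copies of $H$ in $G$ containing it. We always take $n$ large, and pass to subsequences when distinguishing cases.

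\subsection{Preliminary estimates}\label{sec:prelim}
Let $\alpha,\beta$ range over the copies of $H$ in $K_n$. Sorting them by their intersections gives the standard estimates (see~\cite[Chapter~3]{JLR})
\begin{equation}\label{eq:var}
\sigma^2\sim\sum_{\alpha\cap\beta\ne\emptyset}p^{|\alpha\cup\beta|}=\Theta(\mu^2/\Lambda)\qquad\text{and}\qquad\sum_{\beta:\,\beta\cap E\ne\emptyset}p^{|\beta\setminus E|}=O\bigl(|E|^k\mu/\Lambda\bigr)
\end{equation}
for any set $E$ of pairs. By symmetry, $E$ meets $O(\mu|E|/n^2)$ copies in expectation. Note that $\Lambda\le n^2p$ and $\log(1/p)\le2L$. For every closed convex set $\cK$ of vectors $\xi$,
\begin{equation}\label{eq:convex}
\Pr(G\in\cK)\le\exp\Bigl(-\min_{\xi\in\cK}I_p(\xi)\Bigr);
\end{equation}
to see this, take $\xi=\E(G\mid G\in\cK)$ and use subadditivity of entropy.

Our first lemma is a crude bound on $\Phi$. Put $\theta:=\bigl((p+\Lambda^{-1/4})\log(1/p)\bigr)^{1/2}$. Then $\theta\to0$, and $\theta=L^{-\omega(1)}$ if $p\le n^{-c}$ for a constant $c>0$.

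\begin{lemma}\label{lem:crude}
If $0<t\le X(K_n)-\mu$, then $\Phi(t)=O(\theta\Lambda t/\mu)$.
\end{lemma}
\begin{proof}
For $t\le\theta\mu$ take $\xi\equiv p$. Otherwise let $T:=\max\{1,t/\mu\}$. Planting a graph with $N$ copies of $J\subseteq H$ raises the mean by $\Omega(N\mu/(n^{v_J}p^{e_J}))$. If $\Lambda$ is attained by some $J$ with $v_J\ge3$, a clique on $O((T\Lambda)^{1/3})$ vertices therefore raises it by $t$. If not, then $\Lambda=n^2p$, and it suffices to plant $O(Tn^3p^2)$ copies of $K_{1,2}$. One star or several full stars do this with $O(Tn^{3/2}p+Tn^2p^2)$ edges. If the construction does not fit, we plant $K_n$. In each case both the cost and the size of the support are $O(\theta^2T\Lambda)=O(\theta\Lambda t/\mu)$.
\end{proof}

Consider a family of sets of at most $k$ pairs, with repetitions and empty sets allowed. Let $Z_\Delta$ be the largest number of members contained in $G$ that can be selected so that no pair lies in more than $\Delta$ of them. Part~(a) below is essentially Warnke's inequality~\cite{W}. Part~(b) has the sharp constant.

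\begin{lemma}[Light copies]\label{lem:light}
\textup{(a)} If $\sum_\alpha p^{|\alpha|}\le\mu_0$ and $s>0$, then $\Pr(Z_\Delta\ge\mu_0+s)\le\exp\bigl(-s^2/(2k\Delta(\mu_0+s))\bigr)$.

\textup{(b)} Suppose that the family consists of distinct copies of $H$. If $0<\lambda\le s/\sigma^2$ and $\lambda\Delta=o(1)$, then $\Pr(Z_\Delta\ge\mu+s)\le\exp(-(1-o(1))\lambda s/2)$, uniformly in the family.
\end{lemma}
\begin{proof}
Write $Z=Z_\Delta$ and $\psi(\lambda):=\log\E e^{\lambda Z}$, and let $\Pr_\lambda$ have density $e^{\lambda Z-\psi(\lambda)}$. With $\nabla_\alpha:=Z(G\cup\alpha)-Z(G)\in[0,k\Delta]$, we have
\begin{equation}\label{eq:tilt}
\psi'(\lambda)=\E_\lambda Z\le\sum_\alpha\Pr_\lambda(\alpha\subseteq G)=\sum_\alpha p^{|\alpha|}\,\E_\lambda e^{\lambda\nabla_\alpha}.
\end{equation}
Thus $\psi'(\lambda)\le\mu_0e^{\lambda k\Delta}$, and the usual Chernoff calculation gives~(a).

Under $\Pr_\lambda$, the conditional probability of an edge given all other pairs lies in $[p,pe^{\lambda\Delta}]$. So $\Pr_\lambda$ is stochastically between the product measures with these two densities. Moreover, $\nabla_\alpha$ is at most the number $N_\alpha$ of members $\beta\subseteq G\cup\alpha$ that intersect $\alpha$. Using $e^{\lambda\nabla_\alpha}\le1+\lambda e^{\lambda k\Delta}N_\alpha$ and \eqref{eq:var}, in the setting of (b) we obtain
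\begin{equation}\label{eq:psi}
\psi'(\lambda)\le\sum_\alpha p^k+(1+o(1))\lambda\sigma^2.
\end{equation}
Now integrate and apply Markov's inequality.
\end{proof}

\begin{corollary}\label{cor:gauss}
If $\sigma\ll t\le\max\{\sigma L^{O(1)},\mu p^k\}$, then $\Pr(X\ge\mu+t)\le\exp(-(1-o(1))t^2/(2\sigma^2))$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:light}(b) with $\lambda=t/\sigma^2$, noting that $X=Z_\Delta$ when no edge has load above $\Delta$. If $t\le\mu p^k$, this always holds for some $\Delta=O(n^{v-2})$, and $\lambda\Delta=O(p)$. If $t\le\sigma L^{O(1)}$, take $\Delta:=1/(\lambda L)=L^{\omega(1)}\mu/\Lambda$. By \eqref{eq:var}, $\E X_e^j\le O(j^k\mu/\Lambda)^j$. Choosing $j=\lceil Lt^2/\sigma^2\rceil$ gives $\Pr(\max_eX_e>\Delta)\le n^2e^{-j}\le e^{-t^2/\sigma^2}$.
\end{proof}

\subsection{Core argument for Theorem~\ref{thm:main}}\label{sec:core}
This subsection proves the following estimate.

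\begin{prop}\label{prop:sparse}
Fix $c>0$ and let $p\le n^{-c}$. Suppose that $0<t_0\le X(K_n)-\mu$ and $q:=\Phi(t_0)=L^{\omega(1)}$. Then $\Pr(\mu+t\le X\le\mu+2t)\le e^{-q+o(q)}$, uniformly in $t\ge t_0/(1-\eps)$.
\end{prop}
\noindent
By \eqref{eq:Phi} and Lemma~\ref{lem:crude}, every $t\ge t_0$ satisfies
\begin{equation}\label{eq:S}
q=L^{\omega(1)},\qquad\sigma^2q\le t^2,\qquad q\mu/\Lambda\le tL^{-\omega(1)}.
\end{equation}
It follows that $\sigma$, $\mu/n$ and $q\mu/(n^2p)$ are all at most $tL^{-\omega(1)}$. Call a set of at most $(n+q/p)L^{O(1)}$ pairs \emph{thin}. A thin set meets $o(t_0)$ copies in expectation, and is an allowed support in the definition of $\Phi(t_0)$.

We first find a gap between heavy and light objects.

\begin{lemma}[Heavy vertices and edges]\label{lem:gap}
Assume \eqref{eq:S}, and fix $\eta>0$ and $A\ge2$. There is a constant $i_0$ such that the following holds with probability at least $1-e^{-q}$. If $X\le\mu+2t$, then there are $K\in\{L^{2A^i}:0\le i\le i_0\}$, a vertex set $R$ and graphs $F_1\subseteq G'\subseteq G$ such that
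\begin{enumerate}
\item[(i)] $X(G')\ge X-\eta t$, $|R|\le K^2$ and $|F_1|\le qK^2$;
\item[(ii)] every edge of $G'\setminus F_1$ has load at most $\Delta:=t/(qK^A)$;
\item[(iii)] the graph $F:=F_1-R$ has maximum degree at most $qK^{2-A}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C':=(v+k)(2k+3)$, $i_0:=\lceil C'/\eta\rceil$, $K_i:=L^{2A^i}$ and $K_*:=K_{i_0+1}^2$. Let $Y$ be the least number of copies that survive the deletion of at most $K_*$ vertices and $qK_*$ edges. By \eqref{eq:var}, $\sum_e\E X_e^3=O(\sigma^2\mu/\Lambda)$ and $\sum_x\Var X_x=O(\sigma^2)$. So H\"older's inequality and \eqref{eq:S} give
\[
\E(X-Y)\le(qK_*)^{2/3}\Bigl(\sum_e\E X_e^3\Bigr)^{1/3}+\frac{K_*v\mu}n+\Bigl(K_*\sum_x\Var X_x\Bigr)^{1/2}=o(t).
\]
For the lower tail of $Y$ we follow the entropy proof of Janson's inequality in~\cite[Chapter~6]{BLM}. The variable $Y$ is increasing, and $\delta_e:=Y(G)-Y(G-e)\le X_e$. For $\lambda>0$, the modified logarithmic Sobolev inequality~\cite[Theorem~6.6]{BLM}, followed by Harris' inequality, yields
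\[
\operatorname{Ent}(e^{-\lambda Y})\le\sum_e\E\bigl[e^{-\lambda Y}(e^{\lambda\delta_e}-\lambda\delta_e-1)\bigr]\le\frac{\lambda^2}2\sum_e\E\bigl[e^{-\lambda Y(G-e)}X_e^2\bigr]\le k\lambda^2\sigma^2\,\E e^{-\lambda Y}.
\]
Here we used $(1-p)\E e^{-\lambda Y(G-e)}\le\E e^{-\lambda Y}$. Herbst's argument now gives $\Pr(Y\le\E Y-2kt)\le e^{-kt^2/\sigma^2}\le e^{-q}$. Outside this event, $X\le\mu+2t$ implies that any $K_*$ vertices and $qK_*$ edges have total load at most $C't$.

Call a vertex \emph{$K$-heavy} if its load exceeds $t/K$, and an edge if its load exceeds $t/(qK)$. For $K\le K_{i_0+1}$ there are thus at most $C'K$ such vertices and $C'qK$ such edges, with total load at most $C't$. For some $K=K_i$ with $i\le i_0$, the objects that are $K^A$-heavy but not $K$-heavy have total load at most $\eta t$. Delete them to obtain $G'$. Let $R$ be the set of $K$-heavy vertices, and $F_1$ the set of $K$-heavy edges of $G'$. A vertex of $G'-R$ has load at most $t/K^A$, so it lies in at most $kqK^{1-A}$ edges of $F_1$.
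\end{proof}

Let $G_R$ be the set of edges of $G$ meeting $R$. Its \emph{profile} consists of $G[R]$ and the numbers $n_S$. Let $\cost(G_R)$ be the cost of the plan that prescribes $G_R$ and equals $p$ off $R$. By \eqref{eq:cost}, $e^{-\cost(G_R)}$ is exactly the probability of the profile.

\begin{lemma}[Few profiles]\label{lem:profile}
Let $K=L^{O(1)}$. With probability $1-e^{-q+o(q)}$, for every $R$ with $|R|\le K^2$ we have $\cost(G_R)\le q-q/\sqrt L$, and the profile of $G_R$ lies in a deterministic list of length $e^{o(q)}$.
\end{lemma}
\begin{proof}
There are $e^{o(q)}$ sets $R$; fix one. Let $j_0:=\lceil3/c\rceil$, and let $u$ count the edges from $R$ to outside vertices with at least $j_0$ neighbours in $R$. Then $\E n^{cu/2}\le(1+\sum_{j\ge j_0}(K^2n^{-c/2})^j)^n\le2$, so $u\le2q/(cL)$ with probability at least $1-2e^{-q}$. Such a profile is described by $G[R]$, the numbers $n_S$ with $|S|<j_0$, and a list of the larger neighbourhoods. This leaves $\exp(L^{O(1)}+O(q\log K/L))=e^{o(q)}$ profiles. A union bound excludes those of cost above $q-q/\sqrt L$.
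\end{proof}

We turn to the deterministic part of the argument. Fix $K$, $R$, $G_R$ and a graph $F$ on $[n]\setminus R$ that satisfy the bounds on size, degree and cost in the last two lemmas. The letter $C$ denotes constants depending only on $H$. We choose further such constants $C_0,C_1,C_2,C_3$, and finally $A$. \emph{None of the other constants depends on $A$.}

An \emph{embedding} is an injection $\phi:V(H)\to[n]$. For a graph $F'$ on $[n]\setminus R$, let $\cE(F')$ consist of the embeddings that use a vertex of $R$ or an edge of $F'$, and whose edges meeting $R$ all lie in $G_R$. Give $\phi\in\cE(F')$ the weight $p^j/|\Aut H|$, where $j$ counts its edges that avoid $R$ and are not in $F'$. The total weight $W(F')$ satisfies
\begin{equation}\label{eq:W}
W(F')=O\bigl(t\,(1+K|F'|/q)^k\bigr).
\end{equation}
Indeed, if $|F'|\le q/K$, then the plan prescribing $G_R$ and $F'$ has thin support and cost less than $q=\Phi(t_0)$. It therefore has $\E_\xi X<\mu+t_0$, whence $W(F')\le2t$. In general, split $F'$ into parts of size at most $q/(kK)$ and sum over all unions of at most $k$ parts.

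We shall also use a simple fact about injections:
\begin{equation}\label{eq:SDR}
\text{if one embedding has $\phi(l)\in Q_l$ for all $l$, then at least $(2v)^{-v}\textstyle\prod_l|Q_l|$ do.}
\end{equation}
(Keep the given values where $|Q_l|\le2v$, and choose the others greedily.)

Write $\cE:=\cE(F)$ and $w$ for its weights, and let $w(e)$ be the weight of the embeddings using $e$. We build a graph $D\subseteq F$ of edges that will be prescribed exactly. Start with the $\lfloor q/K\rfloor$ edges of largest weight, or all of $F$ if there are fewer. By \eqref{eq:W},
\begin{equation}\label{eq:top}
w(e)\le tK^C/q\qquad\text{for all }e\in F\setminus D.
\end{equation}
A \emph{dense spot} is a pair of vertex sets $S,T$ with $|S||T|\le qK^{C_0}$ that are joined by at least $qK^{-C_0}$ edges of $F\setminus D$. While a dense spot exists, move its edges to $D$. This takes at most $K^{C_0+2}$ steps. The degree bound on $F$ gives $|S|,|T|\ge K^{A-2-C_0}$, and hence $|S|,|T|\le qK^{2C_0+2-A}$. For large $A$, the sizes of all the sets used sum to at most $q/K$.

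For an embedding $\phi$ with $\phi(i)\notin R$, let $S_i(\phi)$ be the set of $x\notin R$ such that $x\phi(l)\in G_R\cup D$ for every edge $il$ of $H$ with $\phi(i)\phi(l)\in G_R\cup D$. The \emph{box} of an edge $ij$ mapped off $R$ is $S_i(\phi)\times S_j(\phi)$. Given $G_R$ and $D$, there are $n^{O(1)}$ boxes. Let $M(\phi)$ be the set of edges of $H$ mapped into $F\setminus D$.

The next lemma is the heart of the proof. It says that a typical $M(\phi)$ is a matching, each edge of which can be moved almost freely within its box.

\begin{lemma}[Matching lemma]\label{lem:match}
Let $ij$ be an edge of $H$. Let $\cA\subseteq\cE$ satisfy $w(\cA)\ge t/K$, and $ij\in M(\phi)$ for all $\phi\in\cA$. Then $\cA$ has a subfamily on which $M(\phi)$ is a matching, the box of $ij$ is constant, and the edge $\phi(i)\phi(j)$ takes at least $qK^{-C_1}$ values.
\end{lemma}
\begin{proof}
In this proof $C$ does not depend on $C_0$ or $C_1$. Pass to a subfamily of weight at least $tK^{-C}$ on which the following are constant: the set $U_0:=\phi^{-1}(R)$, the restriction of $\phi$ to $U_0$, the set $J$ of edges mapped into $F$, and $M:=M(\phi)$. Let $U$ be the set of vertices covered by $J$. For $l\notin U_0$, let $V_l$ be the set of vertices outside $R$ adjacent in $G_R$ to the images of all neighbours of $l$ in $U_0$. Let $w_0$ be the common weight of our embeddings times $\prod_{l\notin U_0\cup U}|V_l|$, and let $\cM$ be the set of their restrictions to $U$. Then $w_0|\cM|\ge tK^{-C}$.

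\emph{Near-extremality.} Put $m:=2qK^2$. Call $(x_l)_{l\in U}$ \emph{feasible} if $0\le x_l\le\log|V_l|$ for all $l$, and $x_l+x_{l'}\le\log m$ for all $ll'\in J$. Given a feasible vector, choose sets $Q_l\subseteq V_l$ of size $\lceil e^{x_l}\rceil$ containing the values of one member of $\cM$. Let $F'$ join $Q_l$ completely to $Q_{l'}$ for each $ll'\in J$. Then $|F'|=O(m)$, so \eqref{eq:W} and \eqref{eq:SDR} give $w_0\prod_l|Q_l|\le tK^C$. Hence every feasible vector satisfies
\begin{equation}\label{eq:LP}
\sum_{l\in U}x_l\le\log|\cM|+C\log K.
\end{equation}

\emph{Entropy.} Let $(\phi_l)_{l\in U}$ be uniform on $\cM$, and let $h$ denote entropy. For each ordering of $U$, the numbers $x_l=h(\phi_l\mid\phi_{l'}:l'\text{ precedes }l)$ are feasible and sum to $\log|\cM|$. The same is true of their average $\bar x$ over all orderings. By \eqref{eq:LP}, no coordinate of $\bar x$ can be raised by more than $C\log K$. So each $l$ occurs in an upper constraint with slack at most $C\log K$ at $\bar x$. Slacks are nonnegative, so this constraint has slack at most $v!\,C\log K$ for every ordering. Placing its variables last, we find that for each $l$ one of the following holds:
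\begin{enumerate}
\item[(a)] $h(\phi_l\mid\text{all other coordinates})\ge\log|V_l|-C\log K$;
\item[(b)] $l$ has a \emph{partner} $l'$ with $ll'\in J$ and $h(\phi_l,\phi_{l'}\mid\text{all other coordinates})\ge\log m-C\log K$.
\end{enumerate}
Fix one alternative, and in case (b) one partner, for each $l$. Since $h(\phi_l)\le\log|V_l|$ and $h(\phi_l,\phi_{l'})\le\log m$, the mutual information between $\phi_l$ and any other coordinate, except that of its partner, is at most $C\log K$.

\emph{Edges of $M$ join partners.} Suppose that $ab\in M$, and that $\phi_a,\phi_b$ have mutual information at most $C\log K$. Let $P(x,y)$ be their joint law, with marginals $P_a,P_b$. The negative part of $\log\frac{P(x,y)}{P_a(x)P_b(y)}$ has mean at most $1$, so this logarithm is at most $C\log K$ with probability at least $1/2$. Also $P(x,y)\ge1/(4m)$ with probability at least $3/4$. Thus $P_a(x)P_b(y)\ge1/(qK^C)$ with probability at least $1/4$. Splitting the values of $P_a(x)$ into $O(L)$ dyadic ranges, we obtain sets $S,T$ with $|S||T|\le qK^C$ and $P(S\times T)=\Omega(1/L)$.

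By \eqref{eq:SDR} and \eqref{eq:top}, each edge $e$ has probability $O(w(e)/(w_0|\cM|))\le K^C/q$. So at least $qK^{-C}$ edges of $F\setminus D$ join $S$ and $T$. For large $C_0$ this is a dense spot, a contradiction.

Hence the ends of each edge of $M$ are each other's partners, and $M$ is a matching. By (b), some value of the coordinates in $U\setminus\{i,j\}$ is compatible with at least $qK^{-C_1}$ edges $\phi_i\phi_j$. This value determines the box of $ij$.
\end{proof}

For a weight function or graph $\omega$ and a set $\tau$ of ordered pairs, write $\omega(\tau):=\sum_{(x,y)\in\tau}\omega_{xy}$. We next cover the relevant part of $F\setminus D$ by a few boxes.

\begin{lemma}[Covering]\label{lem:cover}
There are at most $K^C$ boxes such that the set $B$ of their pairs outside $D$ satisfies $p|B|\le qK^C$ and the following, where $F^*:=F\cap B$. Apart from embeddings of total weight $o(t)$, every $\phi\in\cE$ is \emph{regular}: $M(\phi)$ is a matching, it is mapped into $F^*$, and the box $\tau$ of each of its edges has $F^*(\tau)\ge qK^{-C_1}$.
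\end{lemma}
\begin{proof}
By Lemma~\ref{lem:match} we may discard the embeddings for which $M(\phi)$ is not a matching. We also discard those that avoid $R$ and use only one edge of $F$, as their weight is $O(|F|\mu/(n^2p))=o(t)$.

Call a box $S\times T$ \emph{small} if $p|S||T|\le qK^{C_2}$. Consider the remaining embeddings in which a given edge $ij\in M(\phi)$ has a box that is not small. Group them by their restriction to $V(H)\setminus\{i,j\}$ and by the edges they map into $D$ and into $F$. A group has one box $S\times T$, and at most $2qK^2$ members, of a common weight $w'$. By \eqref{eq:SDR}, moving $ij$ within the box gives $\Omega(|S||T|)$ members of $\cE$, each of weight at least $pw'$. Each member of $\cE$ arises from $O(1)$ groups. So the embeddings considered have weight $O(K^{2-C_2}w(\cE))$, which is $o(t)$ for large $C_2$ by \eqref{eq:W}.

Start with $B=\emptyset$. While some small box contains at least $qK^{-C_1}$ edges of $F\setminus(D\cup B)$, add its pairs outside $D$ to $B$. This takes at most $K^{C_1+2}$ steps. Afterwards, by Lemma~\ref{lem:match}, the embeddings in which $ij\in M(\phi)$ has a small box and is mapped outside $B$ have weight less than $t/K$. So do those in which $ij$ is mapped into $F^*$ and its box has $F^*(\tau)<qK^{-C_1}$.
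\end{proof}

The graph $F^*$ may be too complex for a union bound, so we record only samples of it. Keep each edge of $F^*$ with probability $\rho:=K^{2C_3+3}/q$. For any list of $n^{O(1)}$ sets $\tau$, Chernoff's bound shows that some outcome $\tilde F$ has at most $K^{2C_3+6}$ edges and satisfies
\begin{equation}\label{eq:sample}
|F^*(\tau)-\rho^{-1}\tilde F(\tau)|\le qK^{-C_3}\qquad\text{for all $\tau$ in the list.}
\end{equation}
Let $\tilde F_1$ be such a sample for the list of all boxes, where $C_3>C_1$. Call a box $\tau$ \emph{rich} if $\rho^{-1}\tilde F_1(\tau)\ge\frac34qK^{-C_1}$. The boxes of the edges of $M(\phi)$ are rich for regular $\phi$, and every rich box has $F^*(\tau)\ge\frac12qK^{-C_1}$.

Pairs are now of four \emph{kinds}: meeting $R$, in $D$, in $B$, and \emph{free}. Call an embedding \emph{admissible} if its edges are not all free, its edges meeting $R$ lie in $G_R$, and its edges in $B$ form a matching and have rich boxes. For $\omega\in[0,1]^B$ put
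\[
N(\omega):=\frac1{|\Aut H|}\sum_{\phi\text{ admissible}}p^{\#\{\text{free edges of }\phi\}}\prod_{e\in E(H):\,\phi(e)\in B}\omega_{\phi(e)}.
\]
The regular embeddings that use no pair of $B\setminus F$ have total weight at most $N(F^*)$.

Fix the kinds of all edges of $H$, an edge $ij$ of kind $B$, and the images of all vertices other than $i,j$. The pairs $(x,y)$ that complete this to an admissible embedding with these kinds form a \emph{test}. We count the set of all ordered pairs as a test too. There are $n^{O(1)}$ tests, and they are determined by $R,G_R,D,B,\tilde F_1$. Let $\tilde F_2$ satisfy \eqref{eq:sample} for the list of all tests.

\begin{lemma}[Counting]\label{lem:count}
If $\zeta\in[0,1]^B$ and $|\zeta(\tau)-F^*(\tau)|\le2qK^{-C_3}$ for all tests $\tau$, then $N(F^*)\le N(\zeta)+o(t)$.
\end{lemma}
\begin{proof}
Fix the kinds, and replace $F^*$ by $\zeta$ on one edge $ij$ of kind $B$ at a time. For each placement of the other vertices, the sum over the images of $i,j$ changes by at most $2qK^{-C_3}$. It does not change at all unless the box of $ij$ is rich. In that case, by the degree bound on $F$, at least $\frac14qK^{-C_1}$ pairs of the box lie in $F^*$ and avoid the other vertices.

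Let $F_\zeta$ be a random graph with independent edge probabilities $\zeta$. Consider one of the completions just described, and the event that all its edges weighted by $\zeta$ lie in $F_\zeta$. On this event it belongs to $\cE(F\cup F_\zeta)$, and only the edges declared free can contribute a factor $p$ to its weight. So the total error in this step is at most $8K^{C_1-C_3}\,\E W(F\cup F_\zeta)$. As $\sum_e\zeta_e=O(qK^2)$, \eqref{eq:W} bounds this by $O(K^{C_1-C_3+3k}t)$, which is $o(t)$ for large $C_3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
Let $\eta:=\eps/4$, and assume that $\mu+t\le X\le\mu+2t$ and that the conclusions of Lemmas~\ref{lem:gap} and~\ref{lem:profile} hold. We make all the choices above by a fixed rule, so that $D,B,\tilde F_1,\tilde F_2$ are functions of $(K,R,G_R,F)$.

\emph{Step 1: splitting the count.} Fix $K,R,F$ and condition on $G_R$. Consider the copies given by $\cE$ that use no pair of $B\setminus F$, and apply Lemma~\ref{lem:light}(a) to their sets of pairs avoiding $R$ and $F$. The mean is at most $tK^C$ by \eqref{eq:W}, and at most $N(F^*)+o(t)$ by Lemma~\ref{lem:cover}. So the corresponding $Z_\Delta$ is at most $N(F^*)+\eta t+o(t)$, except with probability $\exp(-qK^{A-C})$. By Chernoff's bound, $|G\cap B|\le qK^C$ except with probability $\exp(-qK^3)$. For large $A$, both bounds survive a union bound over the $\exp(O(qK^2L))$ choices of $(R,F)$.

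By Lemma~\ref{lem:gap}(ii), at most $|G\cap B|\Delta=o(t)$ copies in $G'$ use a pair of $B\setminus F$. The other copies in $G'$ that meet $R$ or $F$ are bounded by the variable just estimated. The remaining ones number at most $Z$, the variable $Z_\Delta$ of the family of copies with only free pairs. Hence
\begin{equation}\label{eq:split}
\mu+t\le X\le Z+N(F^*)+2\eta t+o(t).
\end{equation}
Let $s$ be $(Z-\mu)_+$ rounded down to a multiple of $\eta t$.

\emph{Step 2: counting the data.} The initial edges of $D$ and the dense spots can be chosen in $n^{O(q/K)}=e^{o(q)}$ ways, and the spots contain at most $qK^C$ pairs. For $d:=\lceil q/\sqrt L\rceil$ we have $\binom{qK^C}dp^d\le e^{-2q}$. So we may assume that every such union of spots contains at most $d$ edges of $G$. This leaves $e^{o(q)+O(d\log K)}=e^{o(q)}$ choices for $D$. Given $R$, $G_R$ and $D$, the objects $B,\tilde F_1,\tilde F_2$ have $\exp(L^{O(1)})$ values, and $s$ has $O(1)$ values. So for given $K,R,G_R$ there are $e^{o(q)}$ possible \emph{data} $(D,B,\tilde F_1,\tilde F_2,s)$.

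\emph{Step 3: the data define a plan.} Fix $K,R,G_R$ and data that arise from at least one graph as above. Let $\cK$ be the set of vectors in $[0,1]^B$ that dominate some $\zeta\in[0,1]^B$ with $|\zeta(\tau)-\rho^{-1}\tilde F_2(\tau)|\le qK^{-C_3}$ for all tests $\tau$. This set is closed and convex, and it contains $G\cap B\supseteq F^*$ whenever $G$ has these data. Let $\xi$ minimize $I_p$ on $\cK$. Extend it to a plan $(R,\xi)$ that prescribes $G_R$, equals $1$ on $D$, and equals $p$ on the free pairs.

The support is thin, so Lemma~\ref{lem:count} gives $N(F^*)\le N(\xi)+o(t)\le\E_\xi X-\mu+o(t)$. By \eqref{eq:split}, $\E_\xi X+s\ge\mu+(1-4\eta)t\ge\mu+t_0$. The definition of $q$ therefore gives
\begin{equation}\label{eq:planq}
\cost(R,\xi)+s^2/(2\sigma^2)\ge q.
\end{equation}

\emph{Step 4: the union bound.} Given $G_R$, the events $D\subseteq G$, $G\cap B\in\cK$ and $(Z-\mu)_+\ge s$ are independent. We bound the second by \eqref{eq:convex}. If $s>0$, we bound the third by Lemma~\ref{lem:light}(b) with $\lambda:=\min\{s/\sigma^2,2q/s\}$, for which $\lambda\Delta\le2/(\eta K^A)$. By \eqref{eq:planq}, the conditional probability of the data is at most
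\[
\exp\Bigl(\cost(G_R)-\cost(R,\xi)-(1-o(1))\min\bigl\{s^2/(2\sigma^2),q\bigr\}\Bigr)\le e^{\cost(G_R)-q+o(q)}.
\]
When we average over $G_R$, the factor $e^{\cost(G_R)}$ contributes exactly $1$ for each profile. There are $e^{o(q)}$ choices of $K$, $R$, the profile and the data, which completes the proof.
\end{proof}

\subsection{Extension to larger edge-probabilities}\label{sec:dense}
For $p\ge n^{-c}$ with small $c$, weak regularity is accurate enough beyond the range of Corollary~\ref{cor:gauss}.

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
Let $t_0:=(1-\eps)t$ and $q:=\Phi(t_0)\le t^2/(2\sigma^2)$. By Corollary~\ref{cor:gauss} we may assume that $t=\sigma L^{\omega(1)}$ and $t\ge\mu p^k$. Proposition~\ref{prop:lower}, whose proof uses only Section~\ref{sec:prelim}, gives $2q+O(L^2)\ge-\log\Pr(X\ge\mu+t_0/2)$. Corollary~\ref{cor:gauss} then shows that $q=L^{\omega(1)}$. If $p\le n^{-1/(10k)}$, we finish by summing Proposition~\ref{prop:sparse} over the $O(L)$ relevant deviations $2^it$.

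Let $p\ge n^{-1/(10k)}$. The same comparison gives $q=\Omega(\Lambda p^{2k})=\Omega(n^{1.7})$. By the Frieze--Kannan lemma~\cite{FrK}, $e^{O(n^{3/2})}$ cut-norm balls of radius $n^{7/4}$ cover all adjacency matrices. These balls are convex. By the counting lemma, $\E_\xi X$ varies by $O(n^{v-1/4})=o(t)$ on each of them. So \eqref{eq:convex} yields a vector $\xi$ with
\begin{equation}\label{eq:MF}
\E_\xi X\ge\mu+(1-o(1))t\qquad\text{and}\qquad-\log\Pr(X\ge\mu+t)\ge I_p(\xi)-O(n^{3/2}).
\end{equation}
We may assume that $\xi\ge p$ and $I_p(\xi)\le q$.

Fix a small $\eta>0$, write $\xi_e=p(1+u_e)$, and let $B:=\{e:u_e>\eta\}$. Let $\xi'$ equal $\xi$ on $B$ and $p$ elsewhere, and put $s:=k\mu\sum_{e\notin B}u_e/\binom n2$. Projecting $X$ on the number of edges shows that $\sigma^2\ge(1-p)k^2\mu^2/(p\binom n2)$. As $I_p''(y)\ge1/y$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:small}
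I_p(\xi)\ge I_p(\xi')+\frac{1-p}{1+\eta}\cdot\frac{s^2}{2\sigma^2}.
\end{equation}
By Lemma~\ref{lem:crude}, $|B|=O(q/p)=o(n^2t/\mu)$. So $\xi'$ has an allowed support, and under $\xi'$ the expected number of copies meeting $B$ is $\E_{\xi'}X-\mu+o(t)$. Treating these copies and the others separately, we get
\[
\E_\xi X-\mu\le(1+\eta)^k(\E_{\xi'}X-\mu+s)+o(t).
\]
For small $\eta$ this gives $\E_{\xi'}X+s\ge\mu+t_0$, and thus $I_p(\xi')+s^2/(2\sigma^2)\ge q$. Now \eqref{eq:MF} and \eqref{eq:small} complete the proof.
\end{proof}

\subsection{Extension of the argument to Theorem~\ref{thm:clique}}\label{sec:clique}
We first record three properties of $\Psi$. Since $g'(y)/y$ decreases, the map $x\mapsto g(x^{1/(r-1)})$ is concave. Hence
\begin{equation}\label{eq:chi}
\chi(b)=\min\Bigl\{\sum_in\,g(d_i/n):\ d_i\in[0,n],\ \ p^{\binom{r-1}2}\sum_i\frac{d_i^{r-1}}{(r-1)!}\ge b\Bigr\}.
\end{equation}
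In particular, $\chi$ is increasing and subadditive. Using concavity for $x\le1/2$ and subadditivity for $x>1/2$, we get $\chi((1+\eps)b)\le(1+O(\eps^{1/(r-1)}))\chi(b)$. Therefore
\begin{equation}\label{eq:cont}
\Psi(t)\le\Psi((1+\eps)t)\le\bigl(1+O(\eps^{1/(r-1)})\bigr)\Psi(t).
\end{equation}
Finally, $\Lambda=\min\{n^2p,n^rp^k\}$ gives $\kappa(\mu)=O(\theta^2\Lambda)$. Taking the geometric mean with $t^2/(2\sigma^2)$ shows that $\Psi(t)=O(\theta\Lambda t/\mu)$ for $t\le\mu$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:clique}]
Let $t_0:=(1-\eps)t$ and $q:=\Psi(t_0)$. By \eqref{eq:cont} it suffices to obtain the exponent $(1-\eps)q$. As before, we may assume that $t=\sigma L^{\omega(1)}$ and $t\ge\mu p^k$. By \eqref{eq:PhiPsi} below, the lower bounds on $q$ from Section~\ref{sec:dense} remain valid.

\emph{The case $p\ge n^{-1/(10k)}$.} Take $\xi,B,\xi',s$ as in \eqref{eq:MF} and \eqref{eq:small}. Following Lubetzky and Zhao~\cite{LZ}, we use Finner's generalized H\"older inequality, which gives $r!\,\E_\xi X\le(2\sum_e\xi_e^{r-1})^{r/2}$. Since $1/n\ll t/\mu\ll1$, it follows that
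\[
\sum_e(\xi_e^{r-1}-p^{r-1})\ge(1-o(1))\,\gamma t,\qquad\text{where }\gamma:=n^2p^{r-1}/(r\mu).
\]
The pairs outside $B$ contribute at most $(1+\eta)^r\gamma s$. So, defining $b$ by $\sum_{e\in B}\xi_e^{r-1}=\gamma b$, we have $s+b\ge t_0$ for small $\eta$.

Uniformly in $y\ge(1+\eta)p$ we have $I_p(y)\ge(1-o(1))y^2\log(1/p)$. Indeed, $I_p(y)=\Omega(y)$ throughout, and $I_p(y)\sim y\log(1/p)$ for $y\ge\log^{-2}(1/p)$. Hence $I_p(\xi')\ge(1-o(1))\chi(b)-O(nL)$, and \eqref{eq:MF} and \eqref{eq:small} give the claim.

\emph{The case $p\le n^{-1/(10k)}$.} Now \eqref{eq:S} holds, and it again suffices to bound $\Pr(\mu+t\le X\le\mu+2t)$ for all $t\ge t_0/(1-\eps)$. Apply Lemma~\ref{lem:gap} with $\eta:=\eps/6$ and large $A$, and put $m:=qK^2$ and $z:=\min\{m,n\}$.

Let $J\subseteq K_r$ have $j$ vertices, none isolated, and fractional vertex cover number $\nu\in[1,j/2]$. By~\cite[Theorem~1.3]{JOR}, $F_1$ contains $O(m^\nu z^{j-2\nu})$ copies of $J$. So, given $F_1\subseteq G$, the expected number of cliques meeting $F_1$ exactly in a copy of $J$ is
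\[
O\bigl(f(j,\nu)\,p^{(j-1)\nu-e_J}\bigr),\qquad\text{where }f(j,\nu):=m^\nu z^{j-2\nu}n^{r-j}p^{k-(j-1)\nu}.
\]
Summing degrees against an optimal half-integral cover shows that $e_J\le(j-1)\nu$, and that $e_J\le(j-1)\nu-\frac12$ unless $J$ is a clique or a star. The function $\log f$ is linear in $\nu$, and convex in $j$ along $\nu=1$ and along $\nu=j/2$. We have $f(2,1)\le tL^{-\omega(1)}$ by \eqref{eq:S}. From $q\le\min\{\chi(t),\kappa(t)\}$ we get
\begin{equation}\label{eq:corners}
f(r,1)=mz^{r-2}p^{\binom{r-1}2}\le tK^C\qquad\text{and}\qquad f(r,r/2)=m^{r/2}\le tK^C.
\end{equation}
So all $J$ other than $K_r$ and $K_{1,r-1}$ contribute $o(t)$. We apply Lemma~\ref{lem:light}(a) with a union bound over $F_1$, as in Step~1. With probability at least $1-e^{-q}$, the number of cliques in $G'$ meeting $F_1$ is then at most
\[
X(F_1)+p^{\binom{r-1}2}\sum_x\frac{\deg_{F_1}(x)^{r-1}}{(r-1)!}+\eta t+o(t).
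\]

Let $C'$ be a large constant. Let $R'$ be the set of vertices of $F_1$-degree at least $zK^{-C'}$, and $Q$ the set of those with degree between $\sqrt mK^{-C'}$ and $\sqrt mK^{C'}$. These sets are disjoint, since $z^2/m=L^{\omega(1)}$. By \eqref{eq:corners}, we lose $o(t)$ by restricting the sum to $x\in R'$ and counting only the $d_x$ edges of $F_1$ from $x$ to $[n]\setminus R'$. We also lose $o(t)$ by replacing $X(F_1)$ with $X(F_1[Q])$, because a vertex of degree $d$ lies in at most $\min\{d^{r-1},(2m)^{(r-1)/2}\}$ cliques of $F_1$.

Round $(X(G'\setminus F_1)-\mu)_+$, $X(F_1[Q])$ and the star term down to multiples $s,a,b$ of $\eta t$. Then $s+a+b\ge(1-6\eta)t\ge t_0$. There are $e^{o(q)}$ choices for $K,Q,R',(d_x),s,a,b$. For each choice, the following increasing events occur disjointly.
\begin{itemize}
\item If $s>0$, then $Z_\Delta\ge\mu+s$. As in Step~4, this has probability at most $\exp(-(1-o(1))\min\{s^2/(2\sigma^2),q\})$.
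\item If $a>0$, then $G[Q]$ has at least $\frac12(r!\,a)^{2/r}\ge|Q|^2K^{-C}$ edges, by the Kruskal--Katona bound $r!\,X(F)\le(2|F|)^{r/2}$. This has probability at most $e^{-(1-o(1))\kappa(a)}$.
\item If $b>0$, then each $x\in R'$ has at least $d_x$ neighbours outside $R'$. Here $(z/np)^{r-2}=f(r,1)/f(2,1)=L^{\omega(1)}$, so $d_x\gg np$. By \eqref{eq:chi}, the probability is at most $e^{-(1-o(1))\chi(b)}$.
\end{itemize}
The van den Berg--Kesten inequality~\cite{BK} bounds the probability of disjoint occurrence by the product, which is at most $e^{-q+o(q)}$.
\end{proof}

\small
\normalsize

\appendix
\section{Appendix: Lower bounds on the upper tail}\label{sec:lower}
We realize a plan by a change of measure, create a Gaussian fluctuation away from its support, and combine the two by Harris' inequality.

\subsection{Argument for Theorem~\ref{thm:main}}
The following lemma holds even where the true tail is no longer Gaussian. With $B=\emptyset$ it gives the lower bound in Theorem~\ref{thm:main}(i).

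\begin{lemma}[Gaussian lower bound]\label{lem:gausslower}
Let $B$ be a set of $o(n^2)$ pairs, and let $X^B$ count the copies that avoid $B$. If $\sigma\ll s\ll\mu$, then $\Pr(X^B\ge\E X^B+s)\ge\exp(-(1+o(1))s^2/(2\sigma^2))$.
\end{lemma}
\begin{proof}
Let $\lambda_0:=s/\sigma^2=o(\Lambda/\mu)$. Choose $\Delta$ with $(\mu/(\Lambda\lambda_0))^{1/2}\ll\Delta\ll1/\lambda_0$, so that $\Delta\gg\mu/\Lambda$. We use the notation from the proof of Lemma~\ref{lem:light} for the copies avoiding $B$, with $0\le\lambda\le3\lambda_0$. Stochastic domination and \eqref{eq:var} give
\[
\E_\lambda(X^B-Z)\le\Delta^{-2}\sum_e\E_\lambda X_e^3=O\bigl(\sigma^2\mu/(\Lambda\Delta^2)\bigr)=o(s).
\]
An optimal selection in $G$ can be enlarged by all new members in $G\cup\alpha$ whose edges have load at most $\Delta$ there. So $\nabla_\alpha\ge N_\alpha-N'_\alpha-N''_\alpha/\Delta$. Here $N'_\alpha$ counts the copies $\beta\subseteq G$ intersecting $\alpha$, and $N''_\alpha$ counts the pairs of copies $\beta,\beta'\subseteq G\cup\alpha$ such that $\beta$ intersects both $\alpha$ and $\beta'$.

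Multiply by $p^k$, sum over $\alpha$ and take $\E_\lambda$. By symmetry, avoiding $B$ removes an $o(1)$ fraction of the first sum in \eqref{eq:var}. So the three terms give $(1+o(1))\sigma^2$, $O(p\sigma^2)$ and $O(\sigma^2\mu/(\Lambda\Delta))$. The identity in \eqref{eq:tilt} and $e^x\ge1+x$ now show that $\E_\lambda X^B\ge\E X^B+(1-o(1))\lambda\sigma^2$. Together with \eqref{eq:psi}, this gives
\[
\psi'(\lambda)=\E X^B+\lambda\sigma^2+o(s)\qquad\text{uniformly for }0\le\lambda\le3\lambda_0.
\]
Fix $\eta\in(0,1)$ and take $\lambda=(1+\eta)\lambda_0$. As $\lambda_0s\to\infty$, Chernoff's method shows that $Z-\E X^B=(1+\eta+o(1))s$ with $\Pr_\lambda$-probability $1-o(1)$. Undoing the tilt gives $\Pr(Z\ge\E X^B+s)\ge\exp(-((1+\eta)^2+o(1))s^2/(2\sigma^2))$. Since $Z\le X^B$, the lemma follows.
\end{proof}

\begin{prop}[Realizing a plan]\label{prop:lower}
Fix $\eps\in(0,1]$. If $t\gg\sigma$ and $\mu+(1+\eps)t\le X(K_n)$, then
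\[
-\log\Pr(X\ge\mu+t)\le(1+\eps/2)\,\Phi((1+\eps)t)+O(L^2).
\]
\end{prop}
\noindent
For $t\ge\sigma L^2$ the left side is $\Omega(L^4)$ by Corollary~\ref{cor:gauss}. So the error term can be absorbed, which completes the proof of Theorem~\ref{thm:main}(ii).
\begin{proof}
Let $(R,\xi)$ attain $\Phi((1+\eps)t)$, let $B$ be its support, and put $s:=(\mu+(1+\eps)t-\E_\xi X)_+$. If $s\le\eps t/2$, let $Y:=X$. Otherwise let $Y:=X-X^B$. In the latter case Lemma~\ref{lem:crude} gives $s^2=O(\theta\mu t)$, so $s,t=o(\mu)$ and $|B|=o(n^2)$.

Let $\Pr'$ be the law of $G$ conditioned on agreeing with $\xi$ on the pairs meeting $R$, and let $I'$ be the sum of $I_p(\xi_e)$ over the other pairs. Since $0\le Y\le n^v$, the increasing event $\cA:=\{Y\ge\E_\xi Y-1\}$ has $\Pr_\xi(\cA)\ge n^{-v}$.

Fix a small $\eta>0$ and put $\gamma:=\eta/\log(1/p)$. Comparing second derivatives shows that, for $0\le z\le1/p$,
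\[
z^{1+\gamma}\le1+(1+\gamma)(z-1)+(1+\gamma)\gamma e^\eta(z\log z-z+1).
\]
Applying this to the likelihood ratio of each pair gives $\E'(d\Pr_\xi/d\Pr')^{1+\gamma}\le\exp((1+\gamma)\gamma e^\eta I')$. By H\"older's inequality,
\[
-\log\Pr'(\cA)\le(1+\gamma)e^\eta I'+O(L^2).
\]
If $s\le\eps t/2$, then $\cA$ implies $X\ge\mu+t$. Otherwise this follows from $\cA$ together with the increasing event $X^B\ge\E X^B+s$, which does not involve the pairs meeting $R$. Harris' inequality and Lemma~\ref{lem:gausslower} therefore give, in both cases,
\[
-\log\Pr'(X\ge\mu+t)\le(1+\eps/2)\bigl(I'+s^2/(2\sigma^2)\bigr)+O(L^2).
\]
By symmetry, the same bound holds for every value of $G_R$ with the same profile. This profile has probability $\exp(I'-\cost(R,\xi))\le1$, and the proposition follows.
\end{proof}

\subsection{Argument for Theorem~\ref{thm:clique}}
\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:clique}]
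By Theorem~\ref{thm:main} and \eqref{eq:cont}, it suffices to show that for fixed $\eps>0$ and $\sigma\ll t\ll\mu$,
\begin{equation}\label{eq:PhiPsi}
\Phi((1-\eps)t)\le\Psi(t).
\end{equation}
Let $(s,a,b)$ attain $\Psi(t)$, and let $x$ be as in the definition of $\chi(b)$. Take $R=\emptyset$ and plant a clique on $\lfloor(r!\,a)^{1/r}\rfloor$ vertices. Choose $\lfloor x\rfloor+1$ further vertices. Join all but one of them to the remaining $n-o(n)$ vertices with probability $1$, and the last one with probability $\max\{p,\{x\}^{1/(r-1)}\}$.

As $I_p(y)\le g(y)$ for $y\ge p$, this plan costs at most $\kappa(a)+\chi(b)$. Its support has at most $\Psi(t)+n(x+1)=o(n^2t/\mu)$ pairs. The polynomial $\E_\xi X$ has nonnegative coefficients, so the increases due to the clique and the individual stars at least add up. They total at least $a+b-o(t)-O(\mu/n)=a+b-o(t)$, which proves \eqref{eq:PhiPsi}.
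\end{proof}

\end{document}
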